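\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hm}{\mathscr H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\EG}{E^{\mathrm{GHDS}}}
\newcommand{\EB}{\widehat E^{\mathrm B}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}

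\begin{document}

\title[Discrete Willmore energies and varifolds]{Approximation of the Willmore energy by discrete geometry models in the topology of varifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the $\Gamma$-limit, in the topology of oriented varifolds, of two dihedral angle energies and of Bobenko's conformal energy for closed triangulated surfaces. The limit is the squared $L^2$ norm of the second fundamental form, on the class of all compactly supported oriented integral curvature varifolds. We assume no graph representation, no shape regularity and no bound on area or genus. For the dihedral angle energies, the Delaunay property is replaced by an optimal bound on its total violation. For Bobenko's energy it is not needed at all. For embedded triangulated surfaces, the $\Gamma$-limit is the relaxation of the Willmore energy of smooth embedded surfaces.
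\end{abstract}

\maketitle

\section{Introduction}

In simulations of shells and membranes, a surface is often represented by a triangle mesh, and its bending energy by a sum over the edges of the mesh. Such a sum is meant to approximate the Willmore energy $\int|Dn|^2\dd\Hm^2$, where $n$ is the unit normal. Whether it does depends on the weights in the sum and on the meshes that are allowed. For instance, the unweighted sum of the squared jumps of the normal has a limit that depends on the mesh \cite{SF}.

\medskip

We recall three energies that are designed to avoid this. Let $\cT$ be a closed oriented triangulated surface in $\R^3$, and let $e$ be the edge between two triangles $K,L$. We write $l_e$ for its length, $d_e$ for the distance between the circumcenters of $K$ and $L$, and $\alpha_e$ for the angle between their normals. The energy going back to Grinspun, Hirani, Desbrun and Schr\"oder \cite{GHDS}, and the variant studied by Gladbach and Olbermann \cite{GO}, are
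\[
\EG(\cT)=\sum_e\frac{l_e}{d_e}\alpha_e^2\,,\qquad E(\cT)=\sum_e\frac{l_e}{d_e}|n(K)-n(L)|^2\,.
\]
Bobenko's M\"obius invariant energy \cite{Bo05} uses the angle $\beta_e$ between the oriented circumcircles of $K$ and $L$. With $\chi$ the Euler characteristic, we normalize it as
\[
\EB(\cT)=4\Big(\sum_e\beta_e-\pi\,\#\mathrm{Vertices}(\cT)\Big)+4\pi\chi(\cT)\,.
\]

Bobenko \cite[Theorem 2.12]{Bo08} proved an asymptotic lower bound for his energy on almost regular meshes inscribed in a smooth surface. Gladbach and Olbermann \cite[Theorem 1.1]{GO} proved that $E$ $\Gamma$-converges to the Willmore energy, and indicated how to treat the other two energies. Their result rests on three hypotheses:
\begin{itemize}
\item all surfaces are uniformly Lipschitz graphs over one fixed smooth surface;
\item the angles are bounded below, and all triangles have comparable size;
\item the circumball of each triangle has no vertex in its interior.
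\end{itemize}
The graph hypothesis supplies compactness that ought to come from the energy. Convergence in the natural topology, that of varifolds, is left open in \cite[Remark 1.2 (i)]{GO}. The later work \cite{DGO} concerns a different energy with additional unknowns on the edges, and its theorem is again for shape regular Lipschitz graphs.

\medskip

Here we settle this question. We remove the first two hypotheses, and we find the optimal weakening of the third. Let $\gamma_{K,e}$ be the angle of $K$ opposite to $e$. We define the \emph{Delaunay defect}
\[
D(\cT)=\sum_e(\gamma_{K,e}+\gamma_{L,e}-\pi)_+\,.
\]
It vanishes exactly for the intrinsic Delaunay triangulations of \cite{BS}, and in particular under the third hypothesis above.

Throughout, $\cE$ is any one of $E$, $\EG$, $\EB$. We call a sequence $(\cT_j)$ \emph{admissible} if it stays in a fixed ball, if the largest edge length $\size(\cT_j)$ tends to $0$, and if, in the cases $\cE=E$ and $\cE=\EG$,
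\begin{equation}\label{eq:adm}
\size(\cT_j)\,D(\cT_j)\to0\,.
\end{equation}
The surfaces may intersect themselves. We write $\cT_j\to V$ if the associated oriented varifolds converge to $V$. We set $W(V)=\int|S|^2\dd V$ if $V$ is an oriented integral curvature varifold with shape operator $S$, and $W(V)=\infty$ otherwise. Precise definitions are given in Section \ref{sec:def}.

\begin{thm}\label{thm:main}
\begin{itemize}
\item[(o)] Compactness: Every admissible sequence with $\sup_j\cE(\cT_j)<\infty$ has a subsequence that converges to some $V$ with $W(V)<\infty$.
\item[(i)] Lower bound: If $(\cT_j)$ is admissible and $\cT_j\to V$, then
\[
\liminf_{j\to\infty}\cE(\cT_j)\ge W(V)\,.
\]
\item[(ii)] Upper bound: For every $V$ with $W(V)<\infty$ there is an admissible sequence $\cT_j\to V$ with
\[
\lim_{j\to\infty}\cE(\cT_j)=W(V)\,.
\]
Moreover, $D(\cT_j)=0$ and $\cT_j$ is $\zeta_0$-regular, where $\zeta_0>0$ is universal.
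\item[(iii)] Embedded surfaces: $V$ is the limit of an admissible sequence of embedded triangulated surfaces with bounded energy if and only if it is the limit of smooth closed embedded oriented surfaces with bounded Willmore energy. In this case the $\cT_j$ in \textup{(ii)} can be chosen embedded and with empty circumballs, and the smooth surfaces can be chosen so that their energies converge to $W(V)$.
\end{itemize}
\end{thm}

\begin{rem}\label{rem:main}
\begin{itemize}
\item[(i)] By (iii), the $\Gamma$-limit on embedded triangulated surfaces, which are the ones considered in \cite{GO}, is the lower semicontinuous envelope of the Willmore energy of smooth embedded surfaces. This envelope equals $W$ wherever it is finite.
\item[(ii)] Convergence of graphs in the sense of \cite{GO} implies convergence of varifolds. A Lipschitz graph has finite $W$ exactly if it is of class $W^{2,2}$, and then $W=\int|Dn|^2\dd\Hm^2$. Hence Theorem \ref{thm:main}, with Remark \ref{rem:zeta}, contains the result of \cite{GO}. The condition $\size(\cT_j)\to0$ is used there as well, see \cite[Proposition 3.3]{GO}. Constant sequences show that it cannot be omitted.
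\item[(iii)] For $E$ and $\EG$, condition \eqref{eq:adm} is optimal. Both (o) and (i) fail if it is replaced by $\size(\cT_j)D(\cT_j)\le\eta$, for any $\eta>0$; see Proposition \ref{prop:sharp}.
\item[(iv)] The main step in the upper bound is Proposition \ref{prop:approx}, which says that branched $C^2$ surfaces are dense in energy among oriented integral curvature varifolds. The closest result we know is due to Rupp and Scharrer \cite{RS}. They parametrize and approximate curvature varifolds with $\frac14\int|H|^2<8\pi$, which have multiplicity one. We need no bound of this kind.
\item[(v)] We consider closed surfaces only, and we do not prescribe the genus of the recovery sequence. In particular, we make no claim about minimization at fixed genus.
\end{itemize}
\end{rem}

Several ingredients are borrowed. The identity \eqref{eq:magic} is familiar from finite volume methods \cite{EGH}, and the discrete shape operator of Section \ref{sec:lower} is a version of the one in \cite{CSM}. The grid construction of Section \ref{sec:approx} draws on Whitney's triangulation method \cite{Wh}, the deformation theorem \cite{FF}, the $BV$ estimate for slices \cite{AK}, and Kneser's normal surfaces \cite{Kn}. In Section \ref{sec:upper} we follow the strategy of \cite{GO}, where sheared lattices along the principal directions are completed to a protected net in the sense of \cite{BDG}.

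\subsection*{Plan of the paper}
Section \ref{sec:def} contains the definitions and two lemmas on triangulated surfaces. Compactness and the lower bound are proved in Section \ref{sec:lower}. In Section \ref{sec:approx} we approximate curvature varifolds by $C^2$ surfaces, which are then triangulated in Section \ref{sec:upper}. Section \ref{sec:sharp} shows that \eqref{eq:adm} cannot be weakened.

\section{Definitions and preliminaries}\label{sec:def}

\subsection{General notation}
For $n\in S^2$ we write $P=P_n=\mathrm{Id}-n\otimes n$. Matrices carry the Frobenius norm. The area of a triangle, or of a family of triangles, is denoted by $|\cdot|$. The positive constants $c,C$ may change from line to line.

\subsection{Triangulated surfaces: Definitions}

\begin{defi}
A \emph{triangulated surface} $\cT$ is a simplicial triangulation of a closed oriented surface, possibly disconnected or empty, together with a map to $\R^3$ that is affine and injective on each triangle. It is \emph{embedded} if this map is injective.

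A triangle $K$ has normal $n(K)$, circumcenter $q(K)$ and circumradius $r(K)$. We say that $\cT$ has \emph{empty circumballs} if none of the open balls $B(q(K),r(K))$ contains a vertex. We call $\cT$ \emph{$\zeta$-regular} if all angles are at least $\zeta$ and all triangles have diameter at least $\zeta\size(\cT)$.
\end{defi}

For an edge $e$ of $K$, let $\tau_{K,e}$ be its unit tangent, oriented as $\partial K$. Let $\nu_{K,e}=\tau_{K,e}\times n(K)$ be the outer conormal, and let $a_{K,e}=r(K)\cos\gamma_{K,e}$. The midpoint of $e$ is then $q(K)+a_{K,e}\nu_{K,e}$. For the edge $e$ between $K$ and $L$ we set
\[
s_e=|n(K)-n(L)|\,,\qquad d^0_e=a_{K,e}+a_{L,e}\,,\qquad \beta^0_e=\pi-\gamma_{K,e}-\gamma_{L,e}\,.
\]
Up to sign, $d_e^0$ and $\beta_e^0$ are the values of $d_e$ and $\beta_e$ after unfolding $K\cup L$ into a plane.

The \emph{edge energy} $\cE_e$ is $l_es_e^2/d_e$, $l_e\alpha_e^2/d_e$ or $4(\beta_e-\beta_e^0)$, according to the choice of $\cE$. In the first two cases it is $0$ if $s_e=0$, and $\infty$ if $s_e>0=d_e$. Euler's formula gives $\sum_e\beta_e^0=\pi\#\mathrm{Vertices}(\cT)-\pi\chi(\cT)$. Hence $\cE=\sum_e\cE_e$ in all three cases.

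\subsection{Triangulated surfaces: Two lemmas}

\begin{lma}\label{lem:edge}
For every triangle $K$,
\begin{equation}\label{eq:magic}
\sum_{e\subset K}l_e\,a_{K,e}\,\nu_{K,e}\otimes\nu_{K,e}=|K|\,P_{n(K)}\,.
\end{equation}
For the edge $e$ between $K$ and $L$, with $R_e=r(K)r(L)$,
\begin{gather}
l_ed^0_e=2R_e\sin\beta^0_e\,,\qquad d_e^2=(d_e^0)^2-a_{K,e}a_{L,e}s_e^2\,,\qquad
\cos\beta_e^0-\cos\beta_e=\frac{l_e^2s_e^2}{8R_e}\,,\label{eq:formulas}\\
l_e^2s_e^2\le\cE_e\big(l_e|d_e^0|+R_e\cE_e\big)\,.\label{eq:key}
\end{gather}
Moreover, $\cE_e\ge0$ and $D\le\EB/8$. An embedded $\cT$ with empty circumballs has $D(\cT)=0$.
\end{lma}

\begin{proof}
The identity \eqref{eq:magic} is the divergence theorem for $x-q(K)$ on $K$. From now on we drop the index $e$.

The first formula in \eqref{eq:formulas} follows from $l=2r(K)\sin\gamma_K=2r(L)\sin\gamma_L$. The second follows from $q(K)-q(L)=a_L\nu_L-a_K\nu_K$ and $\nu_K\cdot\nu_L=-1+s^2/2$. At the initial point of $e\subset\partial K$, the oriented circumcircles have the tangents $\cos\gamma_K\,\tau_K+\sin\gamma_K\,\nu_K$ and $-\cos\gamma_L\,\tau_K-\sin\gamma_L\,\nu_L$. Their scalar product is $\cos\beta$, which gives the third formula. In particular $\beta\ge|\beta^0|$, so that $4(\beta-\beta^0)\ge8\max(-\beta^0,0)$ and $D\le\EB/8$.

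We prove \eqref{eq:key}. For $\cE=E$ we may assume $s,d>0$. From $d^2\le(d^0)^2+Rs^2$ we get $d\le|d^0|+Rs^2/d$. Multiplying by $l\cE_e$ gives \eqref{eq:key}. The case of $\EG$ follows since $\alpha\ge s$. For $\EB$, put $b=\beta-\beta^0$. Then
\[
l^2s^2=8R\int_{\beta^0}^\beta\sin t\dd t\le8Rb\big(|\sin\beta^0|+b/2\big)=4b\big(l|d^0|+Rb\big)\,.
\]

Finally, let $p$ be the third vertex of $L$, at height $t$ over $e$. Then $|p-q(K)|^2-r(K)^2=2t(a_L+a_K\cos\alpha)$. If circumballs are empty, this expression and the one with $K,L$ exchanged are nonnegative. Hence $d^0(1+\cos\alpha)\ge0$. For embedded $\cT$ we have $\alpha<\pi$, so $d^0\ge0$ and $\beta^0\ge0$.
\end{proof}

Without shape regularity, a small triangle can have a large circumradius. The next lemma shows that such triangles may be discarded.

\begin{lma}\label{lem:trunc}
Let $h=\size(\cT)$ and $D=D(\cT)$. There is a family $\cG\subset\cT$ of triangles with $r(K)\le2h$ for all $K\in\cG$, such that
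\[
|\cT\setminus\cG|\le Ch^2D\,,\qquad\Hm^1(\partial\cG)\le ChD\,.
\]
Here $\partial\cG$ consists of the edges between $\cG$ and $\cT\setminus\cG$, and $C$ is universal.
\end{lma}

\begin{proof}
For $\rho\in(h,2h)$ let $\cB_\rho=\{K:r(K)>\rho\}$. All angles of $K\in\cB_\rho$ have sine less than $1/2$. So $K$ has one angle larger than $5\pi/6$, opposite to its \emph{long} side $l_0$. The other sides $l_1,l_2$ are opposite to angles $\gamma_1,\gamma_2$, and $l_0=2r(K)\sin(\gamma_1+\gamma_2)$. With $\phi(l)=\arcsin(l/2h)$ we have
\begin{equation}\label{eq:super}
l_0^2-l_1^2-l_2^2\ge4|K|\,,\qquad\phi(l_0)-\phi(l_1)-\phi(l_2)\ge0\,.
\end{equation}
The first inequality is the law of cosines. The second holds because, for $t=r(K)/h>1$, the function $\gamma\mapsto\arcsin(t\sin\gamma)$ is convex on $[0,\gamma_1+\gamma_2]$ and vanishes at $0$.

Call $e$ a \emph{root} if it is the long side of some $K\in\cB_\rho$, and the neighbor $L$ either lies outside $\cB_\rho$ or also has $e$ as its long side. A root of the second kind contributes more than $1$ to $D$, so these roots have total length at most $hD$. For a root of the first kind we have $r(L)\le\rho<r(K)$ and
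\[
\gamma_{K,e}+\gamma_{L,e}-\pi\ge\arcsin\frac{l_e}{2r(L)}-\arcsin\frac{l_e}{2r(K)}\ge\frac{l_e}2\int_{r(L)}^{r(K)}\frac{\mathrm dt}{t^2}\,.
\]
Hence the total length $\lambda(\rho)$ of these roots satisfies $\int_h^{2h}\lambda(\rho)\rho^{-2}\dd\rho\le2D$. We fix $\rho$ with $\lambda(\rho)\le4hD$ and set $\cG=\cT\setminus\cB_\rho$.

Now sum \eqref{eq:super} over $\cB_\rho$. Only roots make a positive contribution to the left hand sides, and every edge of $\partial\cG$ that is not a root makes a negative one. Since $l/2h\le\phi(l)\le l/h$ for $l\le h$, both estimates follow.
\end{proof}

\subsection{Varifolds}
An \emph{oriented varifold} is, for us, a compactly supported Radon measure $V$ on $\R^3\times S^2$. Its first marginal is denoted by $\mu$. For $A\subset\R^3$, we write $\int_A$ for the integral over $A\times S^2$. Convergence means weak-$*$ convergence with supports in a fixed compact set.

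We call $V$ \emph{integral} if
\[
V=(\theta_+\delta_N+\theta_-\delta_{-N})\,\Hm^2\llcorner Z
\]
for a rectifiable set $Z$, a Borel unit normal $N$, and Borel functions $\theta_\pm$ with values in $\{0,1,2,\dots\}$. A family $\cG$ of oriented triangles induces the integral varifold $V_\cG=\sum_{K\in\cG}(\Hm^2\llcorner K)\otimes\delta_{n(K)}$.

\begin{defi}
An integral $V$ is a \emph{curvature varifold} if there is a symmetric $S\in L^2(V;\R^{3\times3})$ with $Sn=0$ such that
\begin{equation}\label{eq:stokes}
\int n\times\big(\nabla_x\varphi+S\nabla_n\varphi\big)\dd V=0\qquad\text{for all }\varphi\in C^1(\R^3\times\R^3)\,.
\end{equation}
In this case $W(V)=\int|S|^2\dd V$.
\end{defi}

The field $S$ is unique, as one sees by disintegrating $V$ over $\mu$ and prescribing $\nabla_n\varphi$ at $\pm N(x)$. Apply \eqref{eq:stokes} to $\varphi n_k$, take the cross product with the $k$-th basis vector, and sum over $k$. This gives the equivalent identity
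\begin{equation}\label{eq:hutch}
\int\big(P\nabla_x\varphi+S\nabla_n\varphi-\varphi\,(\tr S)\,n\big)\dd V=0\,,
\end{equation}
which is the oriented form of Hutchinson's definition \cite{Hu}. In particular, the underlying unoriented varifold is a curvature varifold in the sense of \cite{Hu,Ma}. Its shape operator with respect to $N$ is the average of $S(x,N)$ and $-S(x,-N)$ with weights $\theta_+$ and $\theta_-$. We use three known facts.

\begin{itemize}
\item[(V1)] \cite[Theorem 3.1]{Hu} Let $V_j$ be integral oriented varifolds in a fixed ball. Assume that their masses, their total first variations, and the boundary masses of the associated currents are bounded. Then a subsequence converges to an integral oriented varifold.
\item[(V2)] \cite[Section 1]{Si}, \cite[Appendix A]{KS} If $W(V)<\infty$, then the mean curvature is in $L^2(\mu)$. By the monotonicity formula we may take $Z=\spt\mu$, and there are $c,C,\rho_0>0$ with
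\[
c\rho^2\le\mu(B(x,\rho))\le C\rho^2\qquad\text{for }x\in Z,\ 0<\rho\le\rho_0\,.
\]
\item[(V3)] \cite[Theorem 1 and the paragraphs following it]{Me} If $W(V)<\infty$, then $\mu$-almost all of $Z$ is covered by countably many $C^2$ surfaces $M$. On each of them, the second fundamental forms of $M$ and of the unoriented varifold agree $\mu$-almost everywhere. By convexity, $\int_A|Dn_M|^2\dd\mu\le\int_A|S|^2\dd V$ for Borel sets $A\subset M$.
\end{itemize}

\begin{defi}
A \emph{branched surface} is a continuous map $\Phi$ from a closed oriented surface $\Sigma$ to $\R^3$ with the following property. Each $p\in\Sigma$ has a neighborhood that is mapped onto an embedded $C^2$ disc, either homeomorphically or by a covering that is topologically equivalent to $z\mapsto z^k$ and branched at $p$. It is \emph{embedded} if $\Phi$ is injective. We write $V_\Phi$ for the induced oriented varifold, and $W(\Phi)$ for the integral of $|Dn|^2$ over $\Sigma$ with respect to the induced area.
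\end{defi}

\section{Proof of compactness and lower bound}\label{sec:lower}

Let $(\cT_j)$ be admissible with $\sup_j\cE(\cT_j)<\infty$. By Lemma \ref{lem:edge}, \eqref{eq:adm} then holds for $\EB$ too. Let $\cG_j\subset\cT_j$ be given by Lemma \ref{lem:trunc}, so that
\begin{equation}\label{eq:small}
|\cT_j\setminus\cG_j|\to0\,,\qquad\Hm^1(\partial\cG_j)\to0\,.
\end{equation}
In this section, $\sum_e$ runs over the edges between two triangles of $\cG_j$. For each such edge we fix which of the two is called $K_e$; the other is $L_e$. Parts (o) and (i) of Theorem \ref{thm:main} follow from the next proposition. Its last assertion will be needed for part (iii).

\begin{prop}\label{prop:lower}
Along a subsequence, $\cT_j\to V$ with $W(V)\le\liminf_j\cE(\cT_j)$. Moreover, the measures $\sum_el_es_e\,\delta_{q(K_e)}$ converge to $g\mu$ for some $g\in L^2(\mu)$.
\end{prop}

\begin{proof}
We pass to a subsequence along which $\cE(\cT_j)$ converges to its lower limit $\cE_\infty$. We suppress the index $j$ and write $h=\size(\cT_j)$. We also write $z_K=(q(K),n(K))$, $\tau_e=\tau_{K_e,e}$ and $\nu_e=\nu_{K_e,e}$.

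\emph{Step 1: Compactness.} Let $w_e=l_e|d_e^0|+4h^2\cE_e$. By \eqref{eq:key} and the first formula in \eqref{eq:formulas},
\begin{equation}\label{eq:w}
l_e^2s_e^2\le\cE_ew_e\,,\qquad\sum_e|w_e-l_ed_e^0|\le Ch^2\big(D(\cT)+\cE(\cT)\big)\to0\,.
\end{equation}
We take the trace in \eqref{eq:magic} and sum over $\cG$. Using $|a_{K,e}|\le2h$ on the edges of $\partial\cG$, we get $\sum_ew_e=2|\cG|+o(1)$. By the Cauchy--Schwarz inequality,
\[
\sum_el_es_e\le C(|\cG|+1)^{1/2}\,.
\]
Since $|\nu_{K,e}+\nu_{L,e}|=s_e$, the total first variation of $V_\cG$ is at most $\sum_el_es_e+\Hm^1(\partial\cG)$. Testing with the vector field $x$, which is bounded on the surfaces, gives $2|\cG|\le C(|\cG|+1)^{1/2}$. Therefore $|\cG|$, $\sum_ew_e$ and $\sum_el_es_e$ are bounded. By (V1) and \eqref{eq:small}, a subsequence of $V_\cG$ and $V_\cT$ converges to an integral $V$.

\emph{Step 2: A quadrature formula.} Suppose that for each edge $e$ of a triangle of $\cG$ we are given a function $\psi_e(x,n)$, and that these functions are uniformly bounded and uniformly Lipschitz. We claim that
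\begin{equation}\label{eq:quad}
\sum_ew_e\psi_e(z_{K_e})=\sum_{K\in\cG}\sum_{e\subset K}l_ea_{K,e}\psi_e(z_K)+o(1)\,.
\end{equation}
By \eqref{eq:w} we may replace $w_e$ by $l_e(a_{K_e,e}+a_{L_e,e})$, and the edges of $\partial\cG$ contribute $o(1)$. The remaining error is
\[
\Big|\sum_el_ea_{L_e,e}\big(\psi_e(z_{K_e})-\psi_e(z_{L_e})\big)\Big|\le Ch\sum_el_e(d_e+s_e)\,.
\]
This tends to $0$, because $l_ed_e\le w_e+2hl_es_e$ by \eqref{eq:formulas}. It matters here that we evaluate at the circumcenters, since we have no bound on $\sum_el_e|a_{L_e,e}|$.

\emph{Step 3: The shape operator.} Let $\sigma_e=n(L_e)\cdot\nu_e$. Then
\begin{equation}\label{eq:jump}
|\sigma_e|\le s_e\,,\qquad n(L_e)-n(K_e)=\sigma_e\nu_e-\tfrac12s_e^2\,n(K_e)\,.
\end{equation}
The matrix valued measures $\mathsf S_j=\sum_el_e\sigma_e\,\nu_e\otimes\nu_e\,\delta_{z_{K_e}}$ are bounded, so a subsequence converges to some $\mathsf S$. Let $\Psi(x,n)$ be a smooth matrix field. We apply \eqref{eq:w}, then \eqref{eq:quad} with $\psi_e=|\Psi(x,n)(\tau_e\times n)|^2$, and then \eqref{eq:magic}:
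\[
|\langle\mathsf S_j,\Psi\rangle|^2\le\cE(\cT)\sum_ew_e|\Psi(z_{K_e})\nu_e|^2
=\cE(\cT)\sum_{K\in\cG}|K|\,|\Psi(z_K)P_{n(K)}|^2+o(1)\,.
\]
In the limit, $|\langle\mathsf S,\Psi\rangle|^2\le\cE_\infty\int|\Psi|^2\dd V$. Hence $\mathsf S=SV$ with $\int|S|^2\dd V\le\cE_\infty$. Symmetry and the relation $Sn=0$ pass to the limit.

The same argument with $\psi_e=\psi(x)^2$ gives
\[
\limsup_j\Big|\sum_el_es_e\psi(q(K_e))\Big|^2\le2\cE_\infty\int\psi^2\dd\mu\,,
\]
which proves the assertion about $g$.

\emph{Step 4: Integration by parts.} By \eqref{eq:w} we have $l_e^2s_e^2\le4hl_e\cE_e+4h^2\cE_e^2$. Distinguishing which term on the right is larger, and using $s_e\le2$, we get $l_es_e^2\le8h\cE_e$. Thus $\sum_el_es_e^2\to0$.

Let $\varphi$ be smooth. Stokes' theorem on each triangle, \eqref{eq:jump} and $\tau_e=n(K_e)\times\nu_e$ give
\begin{align*}
\int n\times\nabla_x\varphi\dd V_\cG&=\sum_e\tau_e\int_e\big(\varphi(x,n(K_e))-\varphi(x,n(L_e))\big)\dd\Hm^1+o(1)\\
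&=-\sum_el_e\sigma_e\,\big(\nu_e\cdot\nabla_n\varphi(z_{K_e})\big)\,n(K_e)\times\nu_e+O\Big(\sum_el_e(s_e^2+hs_e)\Big)+o(1)\,.
\end{align*}
The right hand side converges to $-\int n\times S\nabla_n\varphi\dd V$. This proves \eqref{eq:stokes}.
\end{proof}

\begin{rem}\label{rem:zeta}
Compactness also holds without \eqref{eq:adm} if all angles are at least $\zeta>0$. In that case $r(K)\le C(\zeta)h$, and we take $\cG=\cT$ and $w_e=l_e|d_e^0|+R_e\cE_e$. Since $l_e|d_e^0|\le C(\zeta)|K_e|$, the sums involving $w_e$ can be estimated directly, without Step 2. The result is $W(V)\le C(\zeta)\cE_\infty$.
\end{rem}

\section{Approximation of curvature varifolds}\label{sec:approx}

\begin{prop}\label{prop:approx}
Let $W(V)<\infty$.
\begin{itemize}
\item[(i)] There are branched surfaces $\Phi_k$ with $V_{\Phi_k}\to V$ and $\limsup_kW(\Phi_k)\le W(V)$.
\item[(ii)] If $V$ is the limit of an admissible sequence of embedded triangulated surfaces with bounded energy, then the $\Phi_k$ can be chosen embedded.
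\end{itemize}
\end{prop}

The plan is to intersect $V$ with the edges of a fine tetrahedral grid. The tangent planes at the intersection points can be matched along the faces of the grid, which defines an abstract closed surface. We then realize this surface by interpolating between the planes.

\subsection{Choice of a grid}
For (i) let $g=0$, and for (ii) let $g$ be the function from Proposition \ref{prop:lower}. Put $\Theta=1+|S|^2+g^2$ and fix $\eta>0$.

By (V3) and inner regularity, there is a compact set $G\subset Z$ with
\[
\int_{\R^3\setminus G}\Theta\dd V\le\eta
\]
that consists of finitely many disjoint compact subsets of $C^2$ graphs. We may assume that on each of them $N$ is the normal of the graph, and that $\theta_\pm$ are constant and not both zero.

Let $u$ be the signed distance to these graphs, defined in a small neighborhood $O$ of $G$, and let $M=\{u=0\}$. We may assume that $u$ is $C^2$ with bounded second derivatives, that $M$ has finite area, and that $N=\nabla u$ on $G$. We extend $\theta_\pm|_G$ to locally constant functions $m_\pm$ on $O$.

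In this section, $c$ and $C$ depend only on $V$, while $C_\eta$ may also depend on $G$ and $u$. The symbol $o(1)$ refers to $\e\to0$ for fixed $\eta$, and $\e$ is always assumed small.

Divide each cube of $\e\Z^3$ into six tetrahedra in the standard periodic way. There is $c_0\in(0,\frac1{10})$ such that moving each vertex by at most $c_0\e$ gives a triangulation of $\R^3$ that is uniformly bi-Lipschitz equivalent to the original one.

By (V2), the $t\e$-neighborhood of $Z$ has volume at most $Ct\e^3$ in any ball of radius $\e$, for $t\le1$. Hence there are $\kappa=\kappa(V)>0$ and points $z_v$, $v\in\e\Z^3$, with
\[
B(z_v,8\kappa\e)\subset B(v,c_0\e)\setminus Z\,.
\]
We move each $v$ to a point of $B(z_v,\kappa\e)$, chosen uniformly and independently at random. Edges, faces and tetrahedra of the resulting \emph{grid} are denoted by $I$, $F$ and $\Delta$.

Let $x_\Delta$ be the barycenter of $\Delta$ before the displacement, so that $\Delta\subset B(x_\Delta,2\e)$. We set $B_\Delta=B(x_\Delta,10\e)$ and
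\[
\omega_\Delta^2=\int e^{-|x-x_\Delta|/\e}\,\Theta\dd V\,,\qquad
\|f\|_\Delta=\sup_{B(x_\Delta,2\e)}\big(\e^{-1}|f|+|\nabla f|+\e|\nabla^2f|\big)\,.
\]
Call $\Delta$ \emph{active} if $B(x_\Delta,2\e)$ meets $Z$. For active $\Delta$, (V2) and the absence of atoms of $\mu$ give
\begin{equation}\label{eq:omega}
\omega_\Delta\ge c\e\,,\qquad\int_{B_\Delta}(|S|+g)\dd V\le C\e\,\omega_\Delta\,,\qquad\max_\Delta\omega_\Delta=o(1)\,.
\end{equation}
For tetrahedra that touch, the numbers $\omega_\Delta$ are comparable, and so are the norms $\|\cdot\|_\Delta$ on affine functions.

Let $\Lambda$ be a large constant, depending only on $V$. An active $\Delta$ is \emph{good} if
\[
(\mu+\Hm^2\llcorner M)(B_\Delta\setminus G)\le\e^2/\Lambda\,,
\]
and \emph{bad} otherwise. None of these notions depends on the random choice. A good $\Delta$ satisfies $\mu(B_\Delta\cap G)\ge c\e^2$, and in particular $B_\Delta\subset O$.

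\begin{lma}\label{lem:bad}
We have $\sum_{\Delta\text{ bad}}\omega_\Delta^2\le C\eta+o(1)$. The part of $G$ that lies in bad tetrahedra has measure $o(1)$. The number of bad tetrahedra that touch a good one is $o(\e^{-2})$.
\end{lma}

\begin{proof}
The function $w_\e(x)=\sum_{\Delta\text{ bad}}e^{-|x-x_\Delta|/\e}$ is uniformly bounded. For $\mu$-almost every $x\in G$ we have $(\mu+\Hm^2\llcorner M)(B(x,\rho)\setminus G)=o(\rho^2)$ as $\rho\to0$. For such $x$ and any $R$, there is eventually no bad tetrahedron within distance $R\e$ of $x$. Thus $w_\e\to0$ almost everywhere on $G$, and $\int_Gw_\e\Theta\dd V\to0$.

All three claims follow. Indeed, the sum in question equals $\int w_\e\Theta\dd V$, and $w_\e\ge c$ on bad tetrahedra. Finally, a bad tetrahedron that touches a good one contributes at least $c\e^2$ to $\int_Gw_\e\dd\mu$.
\end{proof}

A \emph{crossing} on a segment $I$ is a triple $a=(x_a,n_a,i)$ with $x_a\in I\cap Z$, $n_a=\pm N(x_a)$ and $1\le i\le\theta_\pm(x_a)$. Let $A(I)$ be the set of crossings on $I$. To a crossing we associate the affine function $\ell_a(y)=n_a\cdot(y-x_a)$.

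If $I$ has direction $\tau$, the area formula for $(x,\xi)\mapsto x-\xi$ on $Z\times I$ gives
\begin{equation}\label{eq:area}
\int\rho(y)\sum_{a\in A(I+y)}\psi(x_a,n_a)\dd y=\int\psi(x,n)\,|n\cdot\tau|\int_I\rho(x-\xi)\dd\Hm^1(\xi)\dd V
\end{equation}
for bounded Borel functions $\rho,\psi$. For an oriented triangle $F$, and a function $\chi$ on the space of affine functions, we set
\[
m_F(\chi)=\sum_{I\subset\partial F}\ \sum_{a\in A(I)}\sgn(n_a\cdot\tau_I)\,\chi(\ell_a)\,.
\]

\begin{lma}\label{lem:grid}
If $\Lambda$ is large enough, the grid can be chosen so that every active $\Delta$ has the following properties.
\begin{itemize}
\item[(a)] Each edge of $\Delta$ carries at most $\Lambda$ crossings.
\item[(b)] $|\ell_a(y)|\ge\kappa\e$ for each crossing $a$ on an edge of $\Delta$ and each vertex $y$ of $\Delta$.
\item[(c)] $|m_F(\chi)|\le\Lambda\omega_\Delta$ for each face $F$ of $\Delta$ and each $\chi$ that is $1$-Lipschitz for $\|\cdot\|_\Delta$.
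\item[(d)] If $\Delta$ is good, then its edges do not meet $M\setminus G$, and all crossings on them lie in $G$.
\end{itemize}
\end{lma}

\begin{proof}
We show that for a given $\Delta$, these properties fail with probability at most $C/\Lambda+o(1)$. The event of failure depends only on the four vertices of $\Delta$. So it is independent of the family of all other such events, apart from a bounded number of them. The Lov\'asz local lemma \cite[Chapter 5]{AS} then shows that with positive probability none of these finitely many events occurs.

We rescale so that $\e=1$. By \eqref{eq:omega}, we then have $\int_{B_\Delta}|S|\dd V\le C\omega_\Delta$. To compute an expectation for an edge or a face, we fix the differences of its vertices and integrate over translations first. In this way \eqref{eq:area} yields, for each edge $I$ of $\Delta$ and $\psi\ge0$,
\begin{equation}\label{eq:expect}
\mathbb E\sum_{a\in A(I)}\psi(x_a,n_a)\le C\int_{B(x_\Delta,2)}\psi\dd V\,.
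\end{equation}
The same holds with $M$ in place of $V$. By Markov's inequality, (a) and (d) fail with probability at most $C/\Lambda$.

For (b), let $z=z_v$ belong to a vertex of $\Delta$. Choose a smooth $\chi_0\ge0$, supported in $(-4\kappa,4\kappa)$ and equal to $1$ on $[-2\kappa,2\kappa]$. Let $\gamma(t)=(5-t)_+^2$ and
\[
X(x,n)=\chi_0\big(n\cdot(x-z)\big)\,\gamma(|x-z|)\,\frac{P(x-z)}{|P(x-z)|^2}\,.
\]
Since $|x-z|\ge8\kappa$ on $Z$, this field is $C^1$ with bounded derivatives near $Z\times S^2$. The field $p/|p|^2$ is divergence free in the plane, so
\[
\tr(P\nabla_xX)=\chi_0\big(n\cdot(x-z)\big)\frac{\gamma'(|x-z|)}{|x-z|}\le0\,.
\]
Applying \eqref{eq:hutch} to the components of $X$ gives
\[
V\big(\{(x,n):|x-z|\le4,\ |n\cdot(x-z)|\le2\kappa\}\big)\le C\int_{B_\Delta}|S|\dd V\le C\omega_\Delta\,.
\]
A crossing that violates (b) at this vertex lies in the set on the left. By \eqref{eq:expect}, (b) fails with probability at most $C\omega_\Delta=o(1)$.

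For (c), fix a triangle $F$ with normal $n_F$, and a $1$-Lipschitz $\chi$ of class $C^1$. Let $\rho$ be a smooth function supported in the set of $y$ with $F+y\subset B_\Delta$. Put
\[
\varphi(x,n)=\chi\big(n\cdot(\,\cdot-x)\big)\,,\qquad Y(x)=n_F\int_F\rho(x-\xi)\dd\Hm^2(\xi)\,.
\]
Then $n\times\nabla_x\varphi=0$, and $|\nabla_n\varphi|\le C$ for $x\in B_\Delta$. Also $\curl Y(x)=\int_{\partial F}\rho(x-\xi)\tau\dd\Hm^1(\xi)$. We use \eqref{eq:area}, and then \eqref{eq:stokes} for the components of $\varphi Y$:
\[
\int\rho(y)\,m_{F+y}(\chi)\dd y=\int\varphi\,n\cdot\curl Y\dd V=-\int Y\cdot(n\times S\nabla_n\varphi)\dd V\,.
\]
The right hand side is at most $C\int|\rho|\dd\varpi$ in absolute value. Here $\varpi$ is the image of the measure $(|S|V\llcorner B_\Delta)\otimes(\Hm^2\llcorner F)$ under $(x,n,\xi)\mapsto x-\xi$. It does not depend on $\chi$, and its mass is at most $C\omega_\Delta$.

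Hence, for almost every such $y$, $|m_{F+y}(\chi)|$ is bounded by $C$ times the density of the absolutely continuous part of $\varpi$. Using a countable dense family of functions $\chi$, we obtain $\mathbb E\sup_\chi|m_F(\chi)|\le C\omega_\Delta$. So (c) fails with probability at most $C/\Lambda$.
\end{proof}

From now on $\Lambda$ is absorbed in the constants $C$.

\subsection{Construction of the surface}

\begin{proof}[Proof of Proposition \ref{prop:approx} (i)]
Fix a grid as in Lemma \ref{lem:grid}. Every tetrahedron that contains a crossing is active.

\emph{Step 1: Cells.} The crossings on $I$ are called \emph{$0$-cells over $I$}. By (b), $n_a\cdot\tau_I\neq0$ for each of them.

Consider a face $F$. Taking constant $\chi$ in (c), we see that there are equally many crossings on $\partial F$ with $n_a\cdot\tau>0$ as with $n_a\cdot\tau<0$. By (c) and Kantorovich duality, they can be matched in pairs $(a,a')$ of opposite signs with
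\begin{equation}\label{eq:match}
\|\ell_a-\ell_{a'}\|_\Delta\le C\omega_\Delta\qquad\text{for }\Delta\supset F\,.
\end{equation}
We fix one such matching for each $F$, and call the pairs \emph{$1$-cells over $F$}. By (b), $\ell_a$ and $\ell_{a'}$ have the same signs at the vertices of $\Delta$. Therefore $a$ and $a'$ lie on the two different edges of $F$ on which these functions change sign.

Each edge of $\Delta$ lies in two faces of $\Delta$. So the $0$-cells and $1$-cells over $\partial\Delta$ form disjoint cycles, which we call \emph{$2$-cells over $\Delta$}. By (a), their number and their lengths are bounded.

For each cell $b$ of any dimension, let $\ell_b$ be the function of one of its crossings. If $c$ is a $2$-cell over $\Delta$ and $b$ belongs to $c$, then $\|\ell_b-\ell_c\|_\Delta\le C\omega_\Delta$. In particular, $\ell_b$ and $\ell_c$ have the same signs at the vertices of $\Delta$. Thus $c$ runs around the boundary of the triangle or quadrilateral
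\[
P_c=\Delta\cap\{\ell_c=0\}
\]
some number $k_c\ge1$ of times, without turning back.

\emph{Step 2: The abstract surface.} Let $\Delta_c^\pm$ be the convex hull of the vertices of $\Delta$ at which $\pm\ell_c>0$. A \emph{rung} is a segment from a point of $\Delta_c^-$ to a point of $\Delta_c^+$. Each point of $\Delta\setminus(\Delta_c^-\cup\Delta_c^+)$ lies on exactly one rung, and each rung meets $P_c$ exactly once. The rungs in a face of $\Delta$ depend only on the signs at the vertices of that face.

Let $\pi_c:\Sigma_c\to P_c$ be the $k_c$-fold covering by a disc that is branched over the mean $o_c$ of the vertices of $P_c$. We label the corners and sides of $\Sigma_c$ by the $0$-cells and $1$-cells of $c$. Each $1$-cell belongs to exactly two $2$-cells. We glue the corresponding sides, identifying points that lie over the same rung.

A $0$-cell over $I$ belongs to one $1$-cell over each face containing $I$, and to one corner over each tetrahedron containing $I$. Hence the result is a closed surface $\Sigma$.

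\emph{Step 3: The map $\Phi$.} Call a simplex $\sigma$ of the grid \emph{good} if it is contained in a good tetrahedron. Let $b$ be a cell over $\sigma$. If $\sigma$ is not good, set $u_b=\ell_b$. If $\sigma$ is good, then by (d) all crossings $a$ of $b$ lie in $G$. They satisfy $n_a=\pm\nabla u(x_a)$ with a common sign, and we set $u_b=\pm u$. By Taylor's theorem, for each $2$-cell $c$ over $\Delta$ and each cell $b$ belonging to it, including $b=c$,
\begin{equation}\label{eq:ub}
\|u_b-\ell_c\|_\Delta\le\bar\omega_\Delta:=
\begin{cases}C\omega_\Delta+C_\eta\e&\text{if $\Delta$ touches a good tetrahedron,}\\ C\omega_\Delta&\text{otherwise.}\end{cases}
\end{equation}

By (b), $\dist(o_c,\partial\Delta)\ge c\e$. Fix $\kappa'<\kappa/2$ such that this distance always exceeds $2\kappa'\e$. For each simplex $\sigma$ of the grid, intersect its open star with its $\kappa'\e$-neighborhood. These sets form an open cover of $\R^3$ with Lebesgue number at least $c\e$. Let $(\psi_\sigma)$ be a subordinate smooth partition of unity with $|\nabla^i\psi_\sigma|\le C\e^{-i}$ for $i\le2$. Near a point in the relative interior of $\sigma_0$, only the $\psi_\sigma$ with $\sigma\subset\sigma_0$ are nonzero.

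Let $p\in\Sigma_c$, and let $\sigma\subset\Delta$ be a simplex with $\dist(\pi_c(p),\sigma)<2\kappa'\e$. We define a cell $b_\sigma(p)$ over $\sigma$. For $\sigma=\Delta$ it is $c$. Otherwise, $\sigma$ is an edge or a face that meets $P_c$, by (b). The set $\{x\in P_c:\dist(x,\sigma)<2\kappa'\e\}$ is convex and does not contain $o_c$. So its preimage consists of $k_c$ disjoint copies, each containing exactly one corner or side over $\sigma$. We let $b_\sigma(p)$ be the label of the one in the copy that contains $p$.

Summing over these $\sigma$, we put
\[
f_p=\ell_c+\sum_\sigma\psi_\sigma\big(u_{b_\sigma(p)}-\ell_c\big)\,,\qquad\text{so that}\qquad\|f_p-\ell_c\|_\Delta\le C\bar\omega_\Delta=o(1)\,.
\]
Along a rung, $\ell_c$ increases with slope at least $\kappa$, from a value at most $-\kappa\e$ to a value at least $\kappa\e$. Hence $f_p$ has exactly one zero $\Phi(p)$ on the rung through $\pi_c(p)$, and
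\begin{equation}\label{eq:move}
|\Phi(p)-\pi_c(p)|\le C\e\bar\omega_\Delta\,.
\end{equation}
Let $\sigma_0$ be the simplex whose relative interior contains $\Phi(p)$. By \eqref{eq:move}, every $\sigma$ with $\Phi(p)\in\spt\psi_\sigma$ occurs in the sum. Thus
\begin{equation}\label{eq:germ}
f_p=\sum_{\sigma\subset\sigma_0}\psi_\sigma\,u_{b_\sigma(p)}\qquad\text{near }\Phi(p)\,.
\end{equation}

The point $p$ lies in the interior of a cell over $\sigma_0$. The cells occurring in \eqref{eq:germ} are this cell and its sides or endpoints. If $p$ is on a side of $\Sigma_c$, they do not depend on the $2$-cell $c$ that was used. So $\Phi$ is well defined on $\Sigma$, and $f_{p'}=f_p$ near $\Phi(p)$ for all $p'$ near $p$.

The rungs of the cells around $p$ foliate a neighborhood of $\Phi(p)$, and each of them crosses the $C^2$ surface $\{f_p=0\}$ once. Therefore $\Phi$ maps a neighborhood of $p$ onto a disc in this surface. It does so homeomorphically, except at the branch points of the $\pi_c$, where it is a $k_c$-fold branched covering. With the orientation given by $\nabla f_p$, the map $\Phi$ is a branched surface. It lies within distance $C\e$ of $Z$.

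\emph{Step 4: Estimates.} Over any $\Delta$, the surface has area at most $C\e^2\le C\omega_\Delta^2$, and $|Dn|\le C\bar\omega_\Delta/\e$. By Lemma \ref{lem:bad}, the area and the energy over all bad tetrahedra are at most
\[
C\sum_{\Delta\text{ bad}}\bar\omega_\Delta^2\le C\eta+o(1)\,.
\]

Let $\Delta$ be good. Then $f_p=\pm u$ near $\Phi(p)$ for all $p$ over $\Delta$. The ball of radius $\kappa\e$ around a vertex of $\Delta$ does not meet $G$, so it contains area at most $\e^2/\Lambda$ of $M$. For large $\Lambda$, this forces $|u|\ge\kappa\e/3$ at the vertices. Moreover, $u$ is within $o(1)$ of an affine function in $\|\cdot\|_\Delta$.

If $u$ has the same sign at all vertices, then $M\cap\Delta=\emptyset$, and by (d) there are no cells over $\Delta$. Otherwise, each edge on which $u$ changes sign meets $M$ exactly once. By (d), this point carries $m_\pm$ crossings with normal $\pm\nabla u$, and there are no other crossings. So the numbers $k_c$ of the $2$-cells with $u_c=\pm u$ add up to $m_\pm$. In both cases, the part of $V_\Phi$ over $\Delta$ is
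\[
(m_+\delta_{\nabla u}+m_-\delta_{-\nabla u})\,\Hm^2\llcorner(M\cap\Delta)\,.
\]

Let $M_\e$ be the part of $M$ in good tetrahedra. It lies within distance $C\e$ of the compact set $G$, so $\Hm^2(M_\e\setminus G)=o(1)$. By Lemma \ref{lem:bad}, also $\Hm^2(G\setminus M_\e)=o(1)$. Using (V3), we conclude that
\[
|V_\Phi-V|(\R^3\times S^2)\le C\eta+o(1)\,,\qquad W(\Phi)\le W(V)+C\eta+o(1)\,.
\]
It remains to let $\e\to0$ and then $\eta\to0$.
\end{proof}

\subsection{The embedded case}
Let $\cT_j\to V$ be as in Proposition \ref{prop:approx} (ii), and let $\cG_j$ be as in Section \ref{sec:lower}. We will read off the matchings from $\cG_j$.

\begin{lma}\label{lem:grid2}
If $\Lambda$ is large enough, and $j$ is large enough depending on $\e$, the grid can be chosen so that every active $\Delta$ satisfies \textup{(a)--(d)} and the following.
\begin{itemize}
\item[(e)] For each edge $I$ of $\Delta$ there is a bijection $a\mapsto y_a$ from $A(I)$ to $I\cap\cG_j$ with $|y_a-x_a|+|n(y_a)-n_a|\le\e^3$.
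\item[(f)] Each face $F$ of $\Delta$ is in general position with respect to $\cG_j$ and does not meet $\partial\cG_j$. Moreover, $\sum_{e\cap F\neq\emptyset}s_e\le\Lambda\omega_\Delta$, where $e$ runs over the edges of $\cG_j$.
\end{itemize}
\end{lma}

\begin{proof}
As in Lemma \ref{lem:grid}, it suffices to bound the probability of failure for a given $\Delta$. General position holds almost surely. The face $F$ meets a given edge $e$ with probability at most $Cl_e/\e$. By \eqref{eq:small}, it therefore meets $\partial\cG_j$ with probability tending to $0$. By Proposition \ref{prop:lower} and \eqref{eq:omega},
\[
\limsup_j\,\mathbb E\sum_{e\cap F\ne\emptyset}s_e\le\frac C\e\int_{B_\Delta}g\dd\mu\le C\omega_\Delta\,.
\]
So (f) fails with probability at most $C/\Lambda$ for large $j$.

For (e), fix a direction $\tau$ and $\varphi\in C^1$. For $y\in\tau^\perp$, let $N_j(y)$ be the sum of $\sgn(n\cdot\tau)\varphi(x,n)$ over the intersections of $\cG_j$ with the line $y+\R\tau$. Let $\xi\in C_c^1(\tau^\perp;\tau^\perp)$, extended constantly in the direction $\tau$. By the area formula and Stokes' theorem on each triangle,
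\[
\Big|\int N_j\,\tau\cdot\curl\xi\dd y\Big|=\Big|\int\varphi\,n\cdot\curl\xi\dd V_{\cG_j}\Big|
\le C_\varphi\|\xi\|_\infty\Big(|\cG_j|+\sum_el_es_e+\Hm^1(\partial\cG_j)\Big)\,.
\]
Thus $N_j$ is bounded in $BV$. It converges weakly to the corresponding function for $V$, and hence in $L^1$. Since $\|N_j\|_{L^1}\le\int|\varphi|\,|n\cdot\tau|\dd V_{\cG_j}$, an approximation of $\varphi\sgn(n\cdot\tau)$ shows that the sums without signs converge in $L^1$ too.

So every subsequence has a further subsequence with the following property. On almost every line parallel to $\tau$, the counting measures of the pairs $(x,n)$ for $\cG_j$ converge weakly to the counting measure for $V$. The endpoints of $I$ are not in $Z$. Hence the numbers of points on $I$ eventually agree, and the points and normals converge. Conditioning on the difference of the endpoints of $I$, we find that (e) fails with probability tending to $0$ as $j\to\infty$.
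\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:approx} (ii)]
Fix a grid and $j$ as in Lemma \ref{lem:grid2}, and one bijection for each edge.

\emph{Step 1: Ordered cells.} Since $\cT_j$ is embedded, $F\cap\cG_j$ consists of disjoint simple polygonal curves. Each is either closed or an arc between two points $y_a,y_{a'}$. The arcs are oriented by $n\times n_F$, so $n\cdot\tau$ has opposite signs at the two ends.

When an arc passes over an edge $e$ of $\cG_j$, the affine function defining the oriented plane of the current triangle changes by at most $Cs_e$ in $\|\cdot\|_\Delta$. By (e) and (f), this function stays within $C\omega_\Delta$ of $\ell_a$ along the whole arc. In particular \eqref{eq:match} holds, and we use the arcs as $1$-cells.

Disjoint arcs joining the same two edges of $F$ occur in the same order on both edges, counted from the common vertex. Following a $2$-cell $c$ once around $P_c$ therefore induces an order preserving permutation of its points $y_a$ on a given edge. This permutation is the identity, so $k_c=1$.

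For the same reason, the cells over a simplex $\sigma$ that split the vertices of $\sigma$ into the same two groups are linearly ordered. The order can be read off on any edge that joins the groups. Call one group \emph{lower} and the other \emph{upper}, and number these cells $i(b)=1,2,\dots$ starting from the lower group. Let $\varsigma_b=\pm1$ be the sign of $\ell_b$ on the upper group.

\emph{Step 2: Shifts.} We carry out the previous construction with $u_b$ replaced by
\[
\tilde u_b=u_b-\varsigma_b\,i(b)\,t_\sigma\,.
\]
For good $\sigma$ we take $t_\sigma=t$, where $0<t\le\e^2$. Otherwise we take $t_\sigma=\Lambda'\e\,\omega_{\Delta}$ for some $\Delta\supset\sigma$, where $\Lambda'=\Lambda'(V)$ will be fixed below.

The bound \eqref{eq:ub} persists with larger constants, and so do the estimates over bad tetrahedra. As $t\to0$, the pieces over good tetrahedra converge in $C^2$ to the previous ones. Hence it only remains to show that $\Phi$ is injective.

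Each $\Phi|_{\Sigma_c}$ is injective, because $k_c=1$. Two points with the same image lie in $2$-cells over a common tetrahedron. So we must rule out that there is a point
\begin{equation}\label{eq:meet}
x\in\Phi(\Sigma_c)\cap\Phi(\Sigma_{c'})\qquad\text{for $2$-cells $c\neq c'$ over the same $\Delta$.}
\end{equation}

\emph{Step 3: If \eqref{eq:meet} holds, then $\min_\pm\|\ell_c\mp\ell_{c'}\|_\Delta=o(1)$, uniformly in $c,c',\Delta$.} Suppose this fails along a sequence $\e\to0$. We translate and rescale by $1/\e$. For a subsequence, the grids converge locally to a triangulation, and $\ell_c\to\ell$, $\ell_{c'}\to\ell'$ with $\ell'\neq\pm\ell$. By \eqref{eq:move}, both limits vanish at the limit $x_0$ of the points $x$.

Let $\sigma$ be the simplex whose relative interior contains $x_0$. By (b), it is not a vertex, and $\ell,\ell'$ both change sign on it. So a cell $b$ over $\sigma$ belongs to $c$.

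Over each tetrahedron containing $\sigma$ there is exactly one $2$-cell to which $b$ belongs, and its affine function converges to $\ell$. Consider the arcs of these $2$-cells that lie on the boundary $Q$ of the star of $\sigma$. They form a closed curve in $\cG_j$. Along these arcs the planes of $\cG_j$ converge to $\{\ell=0\}$, which by (b) is transversal to the faces that it meets. So the curve converges uniformly to a simple parametrization of $Q\cap\{\ell=0\}$. In the same way, $c'$ yields a closed curve converging to $Q\cap\{\ell'=0\}$.

Identify the stars with their limit by piecewise affine maps. Radial projection from $x_0$ maps $Q$ homeomorphically to a sphere, and the two limit curves to distinct great circles. These cross transversally, so the two curves in $\cG_j$ intersect for small $\e$. At a common point, the affine function of a triangle of $\cG_j$ is close to both $\ell$ and $\ell'$. This is a contradiction.

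\emph{Step 4: Conclusion.} Assume \eqref{eq:meet}. By Step 3 and (b), $c$ and $c'$ split the vertices of $\Delta$ into the same two groups. Say $i(c)<i(c')$. The affine function $v=\varsigma_c\ell_c-\varsigma_{c'}\ell_{c'}$ satisfies $|\nabla v|=o(1)$.

Let $a,a'$ be the crossings of $c,c'$ on one edge. The function $\varsigma_{c'}\ell_{c'}$ increases from $y_a$ to $y_{a'}$, and $|\ell_c(y_a)|+|\ell_{c'}(y_{a'})|\le C\e\omega_\Delta$. Thus $v(y_a)\ge-C\e\omega_\Delta$. The vertices of $P_c$ are within $C\e\omega_\Delta$ of the points $y_a$. By convexity, $v\ge-C_0\e\omega_\Delta$ on $P_c$, where $C_0$ does not depend on $\Lambda'$. Since $\bar\omega_\Delta\le C_\eta\omega_\Delta$, the bound \eqref{eq:move} now gives
\[
v(x)\ge-C_0\e\omega_\Delta-o(1)\,\e\bar\omega_\Delta\ge-2C_0\e\omega_\Delta\,.
\]

Let $\psi_\sigma(x)\ne0$, and let $b_\sigma,b'_\sigma$ be the cells over $\sigma$ that belong to $c,c'$. The shifts increase $\varsigma_cu_{b_\sigma}-\varsigma_{c'}u_{b'_\sigma}$ by at least $t_\sigma$. This is true whichever group was called lower for $\sigma$.

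If $\sigma$ is good, this difference vanishes before the shift. Otherwise, its value at $x$ before the shift is at least $v(x)-C_1\e\omega_\Delta$, where $C_1$ does not depend on $\Lambda'$. So for large $\Lambda'$ it is positive at $x$ after the shift, in both cases. But \eqref{eq:germ} and \eqref{eq:meet} imply
\[
\sum_\sigma\psi_\sigma(x)\big(\varsigma_c\tilde u_{b_\sigma}(x)-\varsigma_{c'}\tilde u_{b'_\sigma}(x)\big)=0\,.
\]
This contradiction shows that $\Phi$ is injective.
\end{proof}

\section{Surface triangulations and upper bound}\label{sec:upper}

The construction in \cite[Section 4]{GO} is for embedded surfaces and the energy $E$. We give a variant that covers branched surfaces and all three energies.

\begin{prop}\label{prop:triang}
There is $\zeta_0>0$ with the following property. For every branched surface $\Phi$ there are $\zeta_0$-regular triangulated surfaces $\cT_j\to V_\Phi$, with vertices on $\Phi(\Sigma)$, such that
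\[
\size(\cT_j)\to0\,,\qquad D(\cT_j)=0\,,\qquad\limsup_j\cE(\cT_j)\le W(\Phi)\,.
\]
If $\Phi$ is embedded, then the $\cT_j$ are embedded and have empty circumballs.
\end{prop}

\begin{proof}
\emph{Step 1: Lattices.} Fix a transcendental $\theta\in(0,\frac14)$. Let $v_1=(1,0)$, $v_2=(\theta,1)$, $v_3=v_2-v_1$, and $\Gamma=\Z v_1+\Z v_2$. The triangles with sides $\pm v_1,\pm v_2,\pm v_3$ are acute, so they form the Delaunay triangulation of $\Gamma$.

No four points $p_i=k_iv_1+m_iv_2$ lie on a circle. Indeed, they satisfy a nontrivial relation $\sum c_i=0$, $\sum c_ip_i=0$ with rational $c_i$. On a circle we would also have
\[
0=\sum c_i|p_i|^2=\sum c_i\big(k_i^2+2\theta k_im_i+(1+\theta^2)m_i^2\big)\,.
\]
By transcendence, $\sum c_iQ(p_i)=0$ for all quadratic polynomials $Q$. This is impossible, since a product of two affine functions can vanish at any three of the points and not at the fourth. By compactness, there is $\lambda=\lambda(\theta)>0$ such that no four points of $\Gamma$ lie within $2\lambda$ of a circle of radius at most $4$. We may take $\lambda$ as small as we like.

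Let $\eta>0$ be small compared to $\lambda$. By Vitali's theorem there are finitely many disjoint closed \emph{patches} in $\Sigma$, covering all but area $\eta$, with the following properties. Each branch point is the center of a patch. Each patch is mapped onto the graph of a function $f$ over a disc in the tangent plane at its center, either bijectively or by a covering branched at the center. In coordinates along the principal directions at the center,
\[
|\nabla f|\le\eta\,,\qquad|\nabla^2f-\diag(\kappa_1,\kappa_2)|\le\eta\,,
\]
where $\kappa_1,\kappa_2$ are the principal curvatures there. For small $h>0$, let $X_0$ be the set of points in the patches that lie over $h\Gamma$.

\emph{Step 2: Completing the vertex set.} We use the induced distance on $\Sigma$, and $o(1)$ now refers to $h\to0$. Away from a $1000h$-neighborhood of the branch points, orthogonal projection to the tangent plane at $z$ is a \emph{chart} on $B(z,100h)$ that changes distances by $o(h)$.

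Call $X\subset\Sigma$ \emph{generic} if its points have mutual distances at least $h$, and no four of them lie in an annulus
\[
\{x:|\dist(x,z)-\rho|\le\lambda h\}\,,
\]
where $\rho\le3h$ and $z$ is at distance at least $10h$ from the branch points. By Step 1, $X_0$ is generic.

Suppose that $X\supset X_0$ is generic and $\dist(z,X)>2h$ for some $z$. Then $z$ lies outside the patches or within $Ch$ of their boundaries. The number of triples of $X$ in $B(z,8h)$ is universally bounded. If such a triple lies in one of the above annuli, then in a chart it spans a uniformly nondegenerate triangle. All annuli containing the triple then lie within $C\lambda h$ of its circumcircle, so they cover an area of at most $C\lambda h^2$.

For small $\lambda$, we can therefore add a point of $B(z,h)$ to $X$ and keep $X$ generic. After finitely many steps, every point of $\Sigma$ is within $2h$ of $X$.

\emph{Step 3: The triangulation.} Consider the planar Delaunay triangulation of $X$ in the inner half of a chart. Its circumradii are at most $2h+o(h)$. So its sides have lengths in $[h/2,5h]$, and its angles are bounded below by a universal constant. By genericity, all other points of $X$ are at distance at least $\lambda h/2$ outside the circumcircle of each triangle.

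These properties are stable under changing distances by $o(h)$, so the triangulations agree on overlaps of charts. In the patches, at distance $Ch$ from their boundaries, they coincide with the lifted lattice triangulation, because $\eta\ll\lambda$. We use the latter near the branch points as well. This defines a closed oriented simplicial surface with vertex set $X$. Interpolating $\Phi|_X$ affinely, we obtain a $\zeta_0$-regular triangulated surface $\cT$.

Over each chart, $\cT$ is a graph with slope $O(h)$, at distance $O(h^2)$ from the corresponding sheet of $\Phi$. The nearest point projection to this sheet is thus locally bi-Lipschitz with constant $1+o(1)$, and it moves points by $O(h^2)$. Near a branch point we apply this to the embedded disc and lift. We obtain a homeomorphism from $\cT$ to $\Sigma$, and $V_\cT\to V_\Phi$ as $h\to0$.

If $\Phi$ is embedded, then so is $\cT$. In this case all vertices near a triangle lie in one chart. The margin $\lambda h/2$ then shows that the circumballs are empty.

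\emph{Step 4: The energy.} The same margin gives $d_e^0\ge c\lambda h$ and $c\lambda\le\beta_e^0\le\pi-c$ for every edge. In particular $D(\cT)=0$. Also $s_e\le Ch$, where $C$ depends only on $\Phi$. By \eqref{eq:formulas}, each of the three energies satisfies
\[
\cE_e=(1+o(1))\,\frac{l_es_e^2}{d_e^0}\le\frac C\lambda h^2\,.
\]
There are at most $(C\eta+o(1))h^{-2}$ edges outside the lattice part. They contribute at most $C\eta/\lambda+o(1)$.

Now consider a lattice edge $hv_i$, and let $v_k,v_m$ be the other two lattice vectors. The edge is a diagonal of a parallelogram of area $h^2$ with sides $hv_k,hv_m$. The jump of the gradient of the interpolant of $f$ is the mixed second difference of $f$ on this parallelogram, divided by the height $h/|v_i|$. Hence
\[
s_e=h\Big(|v_i|\,\big|v_k\cdot\diag(\kappa_1,\kappa_2)v_m\big|+O(\eta)\Big)\,,\qquad\frac{l_e}{d_e^0}=\frac1{|v_k\cdot v_m|}+O(\eta)\,,
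\]
where the error terms may depend on $\theta$ and $\Phi$. Summing over $i=1,2,3$, we find that the energy per lattice cell, divided by $h^2$, is
\[
\frac{\big(\kappa_2-\theta(1-\theta)\kappa_1\big)^2}{1-\theta+\theta^2}+|v_2|^2(1-\theta)\kappa_1^2+|v_3|^2\theta\kappa_1^2+O(\eta)+o(1)\,.
\]
The first three terms add up to $\kappa_1^2+\kappa_2^2+O(\theta)$. Altogether,
\[
\limsup_{h\to0}\cE(\cT)\le W(\Phi)+C\theta+C(\theta)\eta\,.
\]
We let $\eta\to0$, then $\theta\to0$, and take a diagonal sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (ii) and (iii)]
Weak-$*$ convergence of bounded measures on a fixed compact set is metrizable, so we may form diagonal sequences. Propositions \ref{prop:approx} (i) and \ref{prop:triang} give a sequence with the properties listed in (ii) and with $\limsup_j\cE(\cT_j)\le W(V)$. By part (i), the energies converge to $W(V)$.

If $V$ is a limit of smooth embedded surfaces with bounded Willmore energy, then Proposition \ref{prop:triang} shows that it is the limit of an admissible embedded sequence with bounded energy.

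Conversely, let $V$ be such a limit. Then $W(V)<\infty$ by (i). Proposition \ref{prop:approx} (ii) gives embedded $C^2$ surfaces $\Phi_k$ converging to $V$, with $\limsup_kW(\Phi_k)\le W(V)$. After a small perturbation in $C^2$ they are smooth. Applying Proposition \ref{prop:triang} to them, we obtain an embedded recovery sequence with empty circumballs. Together with (i), the same proposition shows that $\liminf_kW(\Phi_k)\ge W(V)$.
\end{proof}

\section{Necessity of the bound on the Delaunay defect}\label{sec:sharp}

In \cite[Proposition 5.1]{GO} it is shown that the lower bound fails if the Delaunay property is dropped altogether. The following example shows that it already fails at the threshold given by \eqref{eq:adm}.

\begin{prop}\label{prop:sharp}
For every $\eta>0$ there are embedded triangulated surfaces $\cT_j$, all inducing the same varifold $V$, such that $W(V)=\infty$ and
\[
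\size(\cT_j)\to0\,,\qquad\size(\cT_j)D(\cT_j)\le\eta\,,\qquad E(\cT_j)\le\EG(\cT_j)\to0\,.
\]
\end{prop}

\begin{proof}
Let $V$ be the boundary of a regular tetrahedron with side length $\rho=\eta/(36\pi)$. Its first variation is a nonzero measure concentrated on the six creases, so $W(V)=\infty$.

Divide each face into equilateral triangles of side $\rho/j$. This triangulation has $D=0$, and $6j$ of its edges lie on the creases. For each of these edges $e$ in turn, choose a triangle adjacent to $e$. Insert a new vertex in it, close to the midpoint of $e$, and split the triangle into three.

Each insertion creates or changes the contribution to $D$ of at most six edges. Hence the resulting surface $\cT_j$ has $D(\cT_j)\le36\pi j$, while $\size(\cT_j)\le\rho/j$.

Only the edges $e$ on the creases carry energy. Let $K$ be the thin triangle created at $e$. Then $d_e$ is at least the distance $|a_{K,e}|\sin\alpha_e$ of $q(K)$ from the plane of the other triangle at $e$. This distance tends to infinity as the new vertex approaches the midpoint of $e$. So we can arrange that $\EG(\cT_j)\le1/j$.
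\end{proof}

\end{document}
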